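\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title[Faber--Krahn inequalities on symmetric spaces]{Faber--Krahn inequalities and Lifshitz tails on Riemannian symmetric spaces of noncompact type}
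\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article determines the sharp Faber--Krahn inequality for large volumes on Riemannian symmetric spaces of noncompact type and arbitrary rank. The least Dirichlet eigenvalue among open sets of volume $v$ is $|\rho|^2+(\Lambda+o(1))(\log v)^{-2}$, where $\Lambda$ is the first Dirichlet eigenvalue of an explicit simplex in the Weyl chamber. In higher rank, geodesic balls give a strictly larger constant. The proof replaces symmetrization by a restriction estimate on horospheres, and it also yields weighted Fourier inequalities with asymptotically sharp constants. As an application, we find the Lifshitz tail for Poisson obstacles and the asymptotics of the Wiener sausage on all these spaces, extending Sznitman's theorems for real hyperbolic space.
\end{abstract}
\maketitle

\section{Introduction}

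A function that lives on a set of given volume cannot have arbitrarily small energy. The Faber--Krahn inequality is the sharp form of this uncertainty principle. For an open subset $\Omega$ of a Riemannian manifold, put
\[
\lambda_1(\Omega)=\inf\left\{\|\nabla f\|_2^2:\ f\in C_c^\infty(\Omega),\ \|f\|_2=1\right\}.
\]
The problem is to minimize $\lambda_1(\Omega)$ when the volume $|\Omega|$ is prescribed. Our goal is to solve it for large volumes, with the sharp constant, on every Riemannian symmetric space of noncompact type, and to derive the consequences for Brownian motion among random obstacles.

In Euclidean and real hyperbolic spaces the answer is classical; see \cite{Ch}.

\begin{theorem}[Faber--Krahn]
Let $\Omega$ be a bounded domain in a Euclidean or a real hyperbolic space, and let $B$ be a ball of the same volume. Then $\lambda_1(\Omega)\ge\lambda_1(B)$.
\end{theorem}

One of its best known applications is due to Donsker and Varadhan \cite{DV}. Consider the Brownian motion generated by the Laplacian $\Delta$. Its Wiener sausage $S_t$ is the closed $b$-neighbourhood of the path up to time $t$, where $b>0$ is fixed.

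\begin{theorem}[Donsker--Varadhan]
In $\R^n$, for every $\kappa>0$,
\[
\lim_{t\to\infty}t^{-\frac n{n+2}}\log\mathbf E\big[e^{-\kappa|S_t|}\big]=-\inf_\Omega\big(\kappa|\Omega|+\lambda_1(\Omega)\big).
\]
\end{theorem}

This limit governs the \emph{Lifshitz tail}, that is, the decay at the bottom of the spectrum of the density of states of the Laplacian with Poisson obstacles; see \cite{Sz2}. Sznitman \cite{Sz1} found the analogues for real hyperbolic space. There the tail is doubly exponential, and the natural time scale for the sausage of the Brownian bridge is $t/(\log t)^2$.

Now let $\X=G/K$ be a symmetric space of noncompact type and rank $r$. The bottom of its spectrum is $|\rho|^2$, and its Cheeger constant is $2|\rho|$ \cite{Wa}. When $r=1$, a recent preprint of Kalaj \cite{Ka} proves that geodesic balls are isoperimetric, and the Faber--Krahn inequality follows by symmetrization. On products of real hyperbolic spaces one can symmetrize in each factor \cite{HH}. We know of no comparable procedure for irreducible spaces of higher rank. On the Fourier side, Kumar, Pusti, Rana and Singh \cite{KPRS} proved Pitt inequalities with general weights in rank one, and Rana and Ruzhansky \cite{RR} proved shifted Pitt and uncertainty inequalities in arbitrary rank. These inequalities compare the localization of a function with that of its Fourier transform, but their constants are unspecified. To our knowledge, the sharp rate at which the least eigenvalue approaches $|\rho|^2$ has not been found in higher rank, and neither has the Lifshitz tail.

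The notation below is explained in Section \ref{sec:prelim}. Let $\fa^+$ be the open Weyl chamber, and let $x^+\in\overline{\fa^+}$ be the radial part of $x\in\X$. We define
\[
\fS(t)=\{H\in\fa^+:2\rho(H)<t\},\qquad \Omega_\tau=\{x\in\X:2\rho(x^+)<\tau\}.
\]
Throughout, \emph{$\Lambda$ is the first Dirichlet eigenvalue of the Euclidean simplex $\fS(1)$}. Our first main result is the following.

\begin{theorem}\label{thm:FK}
Let $\X$ be a Riemannian symmetric space of noncompact type. As $v\to\infty$,
\[
\inf\{\lambda_1(\Omega):\ \Omega\subset\X\text{ open},\ |\Omega|\le v\}=|\rho|^2+\frac{\Lambda+o(1)}{(\log v)^2}.
\]
The sets $\Omega_\tau$ of volume $v$ realize these asymptotics. If $r\ge2$, geodesic balls do not.
\end{theorem}

For instance, $\Lambda=16\pi^2|\rho|^2$ on $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$. The support condition can be replaced by a weight. Let $f^*$ be the non-increasing rearrangement of $f$, and let
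\[
\cE(f)=\|\nabla f\|_2^2-|\rho|^2\|f\|_2^2 .
\]
By the Plancherel theorem, $\cE(f)$ is the squared $L^2$ norm of the Fourier transform of $f$ with the weight $|\lambda|$. The next result is therefore a weighted Fourier inequality with an asymptotically sharp constant.

\begin{theorem}\label{thm:weight}
Let $w:\R\to[0,\infty)$ be continuous, non-decreasing and unbounded, with $w(0)=0$. Let $\Lambda_w$ be the bottom of the spectrum of $-\Delta_\fa+w(2\rho(H))$ on $\fa^+$ with Dirichlet boundary conditions. Then
\[
\lim_{L\to\infty}\ \inf_{f}\left\{L^2\cE(f)+\int_0^\infty w\Big(\frac{\log s}{L}\Big)f^*(s)^2\,ds\right\}=\Lambda_w,
\]
where the infimum is over $f\in C_c^\infty(\X)$ with $\|f\|_2=1$.
\end{theorem}

We next turn to random obstacles. Let $\omega$ be a Poisson point process on $\X$ with intensity $\kappa\,dx$. Let $O_\omega$ be the union of the closed balls of radius $b$ centred at its points, and let $\cN$ be the integrated density of states of the Dirichlet Laplacian on $\X\setminus O_\omega$; see \eqref{eq:IDS}. We write $\mathbf E^t$ for the expectation with respect to the Brownian bridge from the origin to itself in time $t$, and $B_R$ for the ball of radius $R$ about the origin.

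\begin{theorem}\label{thm:Lif}
Let $\X$ be a Riemannian symmetric space of noncompact type, and let $\kappa,b>0$. Then
\begin{enumerate}[\rm(i)]
\item $\displaystyle\lim_{t\to\infty}\frac{(\log t)^2}{t}\log\mathbf E^t\big[e^{-\kappa|S_t|}\big]=-\Lambda$;
\item $\displaystyle\lim_{E\downarrow0}\sqrt E\,\log\log\frac1{\cN(|\rho|^2+E)}=\sqrt\Lambda$;
\item $\displaystyle\lim_{R\to\infty}(\log R)^2\big(\lambda_1(B_R\setminus O_\omega)-|\rho|^2\big)=\Lambda$ almost surely.
\end{enumerate}
\end{theorem}

On real hyperbolic space of dimension $n$ we have $\Lambda=(n-1)^2\pi^2$, and (i) and (ii) are the results of \cite{Sz1}.

Let us compare our argument with that of \cite{KPRS}, from which we take the idea of pairing a $(1,\infty)$ bound with rearrangements. Those authors turn the Helgason transform into a scalar sublinear operator by taking a norm in the boundary variable. A restriction theorem shows that this operator is of type $(1,\infty)$. Together with a Hausdorff--Young bound and Calder\'on's estimate \cite{Ca}, this controls the operator in terms of $f^*$. What remains is a Euclidean inequality, and necessity is tested on radial functions. Some of our steps resemble these, but we cannot afford to lose any constant factor in the energy.

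We therefore work on horospheres, as in \cite{Io}. Each simple root gives a sub-Laplacian $\cL_i$ on the nilpotent group $N$. We resolve the restriction of $f$ to each horosphere according to the sizes of $\log\cL_1,\dots,\log\cL_r$, and then take a norm in all remaining variables. This produces a scalar function $U$ on $\fa$ whose energy is at most that of $f$, after rescaling. The energy in the directions of $N$ confines $U$ to the Weyl chamber. A restriction estimate in rearranged form (Proposition \ref{prop:restr}) confines it to the region below the remaining face of the simplex. The Weyl chamber with absorbing walls is familiar from the radial theory of Brownian loops \cite{ABJ}; the point here is that it appears for arbitrary functions.

The main difficulty is that the $\cL_i$ do not commute. We show that slowly varying functions of their logarithms commute asymptotically in operator norm. This uses the iterated $TT^*$ argument of Christ \cite{Chr} and Ricci and Stein \cite{RS}, and a device from the theory of quasi-local operators \cite{ST}. Theorem \ref{thm:Lif} is then obtained by a coarse graining of the obstacles, in the spirit of \cite{Sz1,Sz2}.

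The article is organized as follows. Section \ref{sec:prelim} collects background material. Section \ref{sec:restr} contains the restriction estimate, and Section \ref{sec:FK} deduces the lower bounds. In Section \ref{sec:sharp} we test on radial functions, complete the proofs of Theorems \ref{thm:FK} and \ref{thm:weight}, and give examples. Theorem \ref{thm:Lif} is proved in Section \ref{sec:Lif}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Generalities}
The letters $c$ and $C$ stand for positive constants that may change at each occurrence. They depend on $\X$ and on the objects fixed in the argument at hand, but never on the large parameters. We write $|\Omega|$ for the measure of a set, and $\one[T\in J]$ for a spectral projection of a self-adjoint operator $T$.

\subsection{Riemannian symmetric spaces}
The facts in this subsection and the next are standard; see \cite{He1,He2}. Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, with Iwasawa decomposition $G=NAK$. We give $\X=G/K$ a $G$-invariant metric and put $o=eK$. The Lie algebra $\fa$ of $A$ is then a Euclidean space of dimension $r$, which we identify with its dual.

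Let $\Sigma^+$ be the set of positive roots, with root spaces $\mathfrak g_\beta$ of dimension $m_\beta$. Let $2\rho=\sum_{\beta\in\Sigma^+}m_\beta\beta$, and let $W$ be the Weyl group. The simple roots $\alpha_1,\dots,\alpha_r$ give coordinates $H_i=\alpha_i(H)$ on $\fa$. In these coordinates $\fa^+$ is the positive orthant, and $2\rho$ has positive coefficients. We let $\mathbf e\in\fa$ be the vector with all coordinates equal to $1$, and $n_0=2\rho(\mathbf e)$. The spaces $\mathfrak g_{\alpha_i}$ generate the Lie algebra of $N$.

In the coordinates $x=ne^Ho$, with a suitable Haar measure $dn$,
\begin{equation}\label{eq:iwa}
dx=e^{-2\rho(H)}\,dn\,dH,\qquad |\nabla f|^2=|\nabla_Hf|^2+\sum_{\beta\in\Sigma^+}e^{2\beta(H)}\sum_k|X_{\beta,k}f|^2 .
\end{equation}
Here $(X_{\beta,k})_k$ is an orthonormal basis of $\mathfrak g_\beta$, acting as left-invariant vector fields on $N$. For $f\in C_c^\infty(\X)$ we define $F:\fa\to L^2(N)$ by
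\begin{equation}\label{eq:F}
F(H)(n)=e^{-\rho(H)}f(ne^Ho).
\end{equation}
Then $\|f\|_2^2=\int_\fa\|F(H)\|^2dH$, and an integration by parts gives
\begin{equation}\label{eq:energy}
\cE(f)=\int_\fa\Big(\|\nabla F(H)\|^2+\sum_{\beta,k}e^{2\beta(H)}\|X_{\beta,k}F(H)\|^2\Big)dH .
\end{equation}

Every $x\in\X$ can be written as $ke^{x^+}o$ with $k\in K$ and a unique $x^+\in\overline{\fa^+}$, and $x\mapsto x^+$ is $1$-Lipschitz. In these coordinates
\begin{equation}\label{eq:cartan}
dx=c\,e^{2\rho(H)}\prod_{\beta\in\Sigma^+}\big(1-e^{-2\beta(H)}\big)^{m_\beta}\,dk\,dH,\qquad H=x^+ .
\end{equation}
Consequently, as $\tau,R\to\infty$,
\begin{equation}\label{eq:vol}
\log|\Omega_\tau|=\tau+O(\log\tau),\qquad \log|B_R|=2|\rho|R+O(\log R).
\end{equation}

\subsection{Fourier transform and heat kernel}
Let $\varpi(\lambda)=\prod_\beta\langle\beta,\lambda\rangle$, the product being over the $d$ indivisible positive roots, and let $\nu=r+2d$. By the Gindikin--Karpelevi\v c formula, the Plancherel density has the form $\varpi(\lambda)^2\mathbf b(\lambda)$, where $\mathbf b$ is continuous and $\mathbf b(\lambda)\ge c(1+|\lambda|)^{-d}$. If $f\in C_c^\infty(B_R)$ is $K$-invariant, its spherical transform $\widehat f$ is the Euclidean Fourier transform of a smooth $W$-invariant function supported in $\{|H|\le R\}$. Moreover,
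\begin{equation}\label{eq:planch}
\|f\|_2^2=\int_\fa|\widehat f|^2\varpi^2\mathbf b\,d\lambda,\qquad \cE(f)=\int_\fa|\lambda|^2|\widehat f|^2\varpi^2\mathbf b\,d\lambda .
\end{equation}
Let $p_t$ be the kernel of $e^{t\Delta}$, and $p_t^\Omega$ the Dirichlet heat kernel of an open set $\Omega$. For $t\ge1$,
\begin{equation}\label{eq:heat}
p_t(o,o)\asymp t^{-\nu/2}e^{-|\rho|^2t},\qquad p_t^\Omega(x,x)\le p_1(o,o)\,e^{-(t-1)\lambda_1(\Omega)} .
\end{equation}
The first estimate is in \cite{AJ}. The second follows from the semigroup property and the spectral theorem.

\subsection{Rearrangements}
For a square integrable function $g$ on $\X$ or on $N$, and $s>0$,
\begin{equation}\label{eq:rearr}
\int_s^\infty g^*(y)^2\,dy=\min\big\{\|g-g\one_Z\|_2^2:\ |Z|\le s\big\}.
\end{equation}
For $f\in L^2(\X)$, $L>0$ and $t\ge0$ we put
\[
\theta_{f,L}(t)=\int_{e^{tL}}^\infty f^*(s)^2\,ds .
\]

\section{A restriction estimate on horospheres}\label{sec:restr}

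All operators in this section act on $L^2(N)$. Let $\cR$ be the right regular representation of $N$, and put $\cR(\mu)=\int\cR(n)\,d\mu(n)$ for a finite measure $\mu$. Let $N_i$ be the connected subgroup whose Lie algebra is generated by $\mathfrak g_{\alpha_i}$. It is a stratified group, with sub-Laplacian
\[
\cL_i=-\sum_kX_{\alpha_i,k}^2 .
\]
We regard $\cL_i$ as a non-negative self-adjoint operator on $L^2(N)$. Then $e^{-t\cL_i}=\cR(\sigma_{i,t})$, where the $\sigma_{i,t}$ are symmetric probability measures on $N_i$. They are absolutely continuous with respect to the Haar measure of $N_i$, and they tend weakly to the unit mass at the identity as $t\to0$ \cite{Fo}. Since $N_i$ is closed and noncompact, $\cL_i$ is injective. We may thus define
\[
T_i=-\tfrac12\log\cL_i .
\]
For $H\in\fa$, the operator $V_H\xi(n)=e^{\rho(H)}\xi(e^Hne^{-H})$ is unitary, and
\begin{equation}\label{eq:dil}
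V_H^{-1}\cL_iV_H=e^{2H_i}\cL_i,\qquad V_H^{-1}T_iV_H=T_i-H_i .
\end{equation}

For $I\subset\{1,\dots,r\}$, let $N_I$ be the closed connected subgroup generated by the $N_i$ with $i\in I$. Let $\cJ_I$ be the closure in operator norm of $\{\cR(k):k\in L^1(N_I)\}$.

\begin{lemma}\label{lem:ideal}
Let $\varphi_i\in C([-\infty,\infty])$ satisfy $\varphi_i(-\infty)=0$ for $i\in I$. Then the product of the operators $\varphi_i(T_i)$, $i\in I$, taken in any order, belongs to $\cJ_I$.
\end{lemma}

\begin{proof}
Each $\varphi_i(T_i)$ is a function of $\cL_i$ of class $C_0([0,\infty))$. By the Stone--Weierstrass theorem, we may assume that it equals $e^{-t_i\cL_i}$ with $t_i>0$. Call the product $M$.

Every word $(i_1,\dots,i_m)$ in the letters of $I$ defines a polynomial multiplication map $N_{i_1}\times\dots\times N_{i_m}\to N_I$. The images of these countably many maps cover $N_I$, so one of them has positive Haar measure. By Sard's theorem, that map is a submersion at some point. The same is then true for every word that contains this one as a subsequence. A polynomial map that is a submersion somewhere is a submersion almost everywhere, so it sends absolutely continuous measures to absolutely continuous measures. It follows that $(M^*M)^m=\cR(k)$ with $k\in L^1(N_I)$, if $m$ is large.

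Now $\cJ_I$ is a closed two-sided ideal in the $C^*$-algebra generated by the operators $\cR(\mu)$, where $\mu$ is a finite measure on $N_I$. In the quotient $C^*$-algebra, $M^*M$ is positive and nilpotent, hence zero. Thus $M\in\cJ_I$.
\end{proof}

We fix a continuous function $\psi:[-\infty,\infty]\to[0,1]$ that vanishes on $[-\infty,-1]$ and equals $1$ on $[0,\infty]$. We put
\[
M_H=\psi(T_1-H_1)\cdots\psi(T_r-H_r)=V_H^{-1}M_0V_H .
\]
The next lemma plays the role of the $(1,\infty)$ restriction bound.

\begin{lemma}\label{lem:1inf}
There is a function $\eta_0$, with $\eta_0(s)\to0$ as $s\to0$, such that
\[
\|M_H\xi\|\le\eta_0\big(e^{-2\rho(H)}s\big)\|\xi\|
\]
whenever $H\in\fa$ and $\xi$ vanishes outside a set of measure at most $s$.
\end{lemma}

\begin{proof}
The function $V_H\xi$ vanishes outside a set of measure at most $e^{-2\rho(H)}s$, so we may assume $H=0$. Given $\delta>0$, Lemma \ref{lem:ideal} provides $k\in C_c(N)$ with $\|M_0-\cR(k)\|\le\delta$. The operator $\cR(k)^*\cR(k)$ is of type $(1,\infty)$ with norm at most $\|k\|_2^2$. Hence
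\[
\|M_0\xi\|\le\delta\|\xi\|+\|k\|_2\|\xi\|_1\le\big(\delta+\|k\|_2\,s^{1/2}\big)\|\xi\|. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:comm}
For all $i,j$ and all $\varphi_1,\varphi_2\in C([-\infty,\infty])$,
\[
\lim_{L\to\infty}\big\|[\varphi_1(T_i/L),\varphi_2(T_j/L)]\big\|=0 .
\]
\end{lemma}

\begin{proof}
Let $i\ne j$ and $P_a=\one[T_i\ge a]$. We first claim that
\begin{equation}\label{eq:band}
\gamma(m):=\sup_{a,a'\in\R}\big\|(1-P_{a-m})\,\psi(T_j-a')\,P_a\big\|\longrightarrow0\qquad(m\to\infty).
\end{equation}
The roots $\alpha_i$ and $\alpha_j$ are linearly independent, so by \eqref{eq:dil} we may take $a=a'=0$. Put $M=\psi(T_j)\psi(T_i)$, which lies in $\cJ_{\{i,j\}}$, and $t=e^{-2m}$. We have $\psi(T_i)P_0=P_0$, and $t\cL_i\ge1$ on the range of $1-P_{-m}$. Therefore
\[
\gamma(m)\le\|(1-P_{-m})M\|\le2\|(1-e^{-t\cL_i})M\|.
\]
If $M$ is replaced by $\cR(k)$ with $k\in L^1(N_{\{i,j\}})$, the last norm is at most $\|k-\sigma_{i,t}*k\|_1$, which tends to $0$ with $t$. The claim follows by density.

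By linearity and density, we may assume that $\varphi_1,\varphi_2$ are real and smooth, vanish at $-\infty$, and have compactly supported derivatives. The self-adjoint operator
\[
B=\int_\R\varphi_2'(y)\,\psi(T_j-Ly)\,dy
\]
differs from $\varphi_2(T_j/L)$ by $O(1/L)$ in norm. It satisfies $\|B\|\le C$ and $\|(1-P_{a-m})BP_a\|\le C\gamma(m)$ for all $a$.

For $k\in\mathbb Z$, put $a_k=2mk$ and $c_k=\varphi_1(a_k/L)-\varphi_1(a_{k-1}/L)$. Then $|c_k|\le Cm/L$ and $\sum|c_k|\le C$. The finite sum $\sum c_kP_{a_k}$ differs from $\varphi_1(T_i/L)$ by $O(m/L)$. The commutator $[B,P_a]$ is $(1-P_a)BP_a$ minus its adjoint, and
\[
\big\|(1-P_a)BP_a-(P_{a-m}-P_a)\,B\,(P_a-P_{a+m})\big\|\le C\gamma(m).
\]
For different $a=a_k$, the operators $(P_{a-m}-P_a)B(P_a-P_{a+m})$ have mutually orthogonal ranges, and so do their adjoints. Their sum with the coefficients $c_k$ therefore has norm at most $\|B\|\max|c_k|$. Altogether, for $m\ge1$,
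\[
\big\|[\varphi_1(T_i/L),\varphi_2(T_j/L)]\big\|\le C\big(\gamma(m)+m/L\big).
\]
It remains to take $m=\sqrt L$.
\end{proof}

We can now resolve a function according to all the $T_i$ at once. Fix $\eps\in(0,1)$ and a real function $\chi\in C_c^\infty((-\eps,\eps))$ with $\int_\fa\prod_i\chi(h_i)^2\,dh=1$. For $h\in\fa$ and $L\ge1$, define
\[
Q_h=\chi(T_r/L-h_r)\cdots\chi(T_1/L-h_1).
\]
Integrating in $h_r,\dots,h_1$ in this order, we obtain the exact identity
\begin{equation}\label{eq:res}
\int_\fa\|Q_h\xi\|^2\,dh=\|\xi\|^2 .
\end{equation}
Also, \eqref{eq:dil} gives $V_H^{-1}Q_hV_H=Q_{h+H/L}$. For $t\ge0$, consider the compact simplex
\[
D(t)=\{h\in\fa:\ h_i\ge-2\eps\text{ for all }i,\ \ 2\rho(h)\le t+(n_0+1)\eps\}.
\]
The following is our substitute for Calder\'on's estimate.

\begin{proposition}\label{prop:restr}
Fix $\eps\in(0,1)$ and $t\ge0$. There is a function $\eta$, with $\eta(L)\to0$ as $L\to\infty$, such that for all $\xi\in C_c^\infty(N)$ and $H\in\fa$,
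\begin{multline*}
\Big(\int_{\fa\setminus D(t)}\|Q_{z+H/L}\,\xi\|^2\,dz\Big)^{1/2}\\
\le\eta(L)\|\xi\|+e^{-\eps L/2}\sum_{i=1}^re^{H_i}\|\cL_i^{1/2}\xi\|+\Big(\int_{e^{2\rho(H)+tL}}^\infty\xi^*(s)^2\,ds\Big)^{1/2}.
\end{multline*}
\end{proposition}

\begin{proof}
Replacing $\xi$ by $V_H\xi$ reduces the statement to $H=0$. Put
\[
Y=1-\int_{D(t)}Q_h^*Q_h\,dh .
\]
By \eqref{eq:res}, $0\le Y\le1$ and the left-hand side equals $\|Y^{1/2}\xi\|$.

Choose a continuous function $\psi_\eps:[-\infty,\infty]\to[0,1]$ that vanishes on $[-\infty,-\eps]$ and equals $1$ on $[-\eps/2,\infty]$. Let $\Phi=\psi_\eps(T_1/L)\cdots\psi_\eps(T_r/L)$. The factors are contractions, so
\[
\|\xi-\Phi\xi\|\le\sum_i\big\|\one[T_i<-\eps L/2]\,\xi\big\|\le e^{-\eps L/2}\sum_i\|\cL_i^{1/2}\xi\|.
\]
Choose $Z\subset N$ realizing the minimum in \eqref{eq:rearr} for $s=e^{tL}$, and put $\zeta=\xi\one_Z$. Then
\[
\|Y^{1/2}\xi\|\le\|\xi-\Phi\xi\|+\|\xi-\zeta\|+\|Y^{1/2}\Phi\zeta\|.
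\]
It remains to prove that $\|Y^{1/2}\Phi\zeta\|=o(1)\|\zeta\|$, uniformly over all $\zeta$ that vanish outside a set of measure at most $e^{tL}$.

Let $\mathfrak B$ be the $C^*$-algebra of bounded families $(A_L)_{L\ge1}$ of operators, modulo the families that tend to zero in norm. By Lemma \ref{lem:comm}, the $r$ maps $\varphi\mapsto(\varphi(T_i/L))_L$ are unital $*$-homomorphisms from $C([-\infty,\infty])$ to $\mathfrak B$ with commuting ranges. They therefore define a $*$-homomorphism
\[
\Theta:C([-\infty,\infty]^r)\to\mathfrak B .
\]
If a self-adjoint family $(A_L)$ represents $\Theta(g)$ with $g\ge0$, then $A_L\ge-o(1)$.

The map $h\mapsto Q_h$ is Lipschitz in operator norm, uniformly in $L$. Approximation by Riemann sums then shows that $\Phi^*Y\Phi$ represents $\Theta(g)$, where
\[
g(z)=\Big(1-\int_{D(t)}\prod_i\chi(z_i-h_i)^2\,dh\Big)\prod_i\psi_\eps(z_i)^2 .
\]
We have $0\le g\le1$. If $z_i\ge-\eps$ for all $i$ and $2\rho(z)\le t+\eps$, then $z+[-\eps,\eps]^r\subset D(t)$, so $g(z)=0$. Hence $g$ is supported in the compact set
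\[
\mathcal C=\{z\in[-\eps,\infty]^r:\ 2\rho(z)\ge t+\eps\}.
\]
For each $z\in\mathcal C$, choose $h\in\fa$ with $h_i<z_i$ for all $i$ and $2\rho(h)>t$. Choose also continuous functions $\varphi_i:[-\infty,\infty]\to[0,1]$ that vanish on $[-\infty,h_i]$ and equal $1$ near $z_i$. By compactness, $g$ is bounded by a finite sum of the functions $\prod_i\varphi_i^2$. Therefore
\[
\|Y^{1/2}\Phi\zeta\|^2\le\sum\|\Psi\zeta\|^2+o(1)\|\zeta\|^2,\qquad\Psi=\varphi_1(T_1/L)\cdots\varphi_r(T_r/L),
\]
where the finite sum does not depend on $L$.

Consider one term of this sum. We have $\varphi_i(T_i/L)\big(1-\psi(T_i-Lh_i)\big)=0$. By Lemma \ref{lem:comm}, the factor $\varphi_i(T_i/L)$ can be moved to the right end of $\Psi$ with an error $o(1)$. Hence $\|\Psi(1-\psi(T_i-Lh_i))\|=o(1)$ for each $i$, and telescoping gives $\|\Psi(1-M_{Lh})\|=o(1)$. By Lemma \ref{lem:1inf},
\[
\|\Psi\zeta\|\le\Big(\eta_0\big(e^{(t-2\rho(h))L}\big)+o(1)\Big)\|\zeta\|=o(1)\|\zeta\|. \qedhere
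\]
\end{proof}

\section{The Faber--Krahn inequality on symmetric spaces of noncompact type}\label{sec:FK}

All our lower bounds come from the following comparison theorem. It can be viewed as a P\'olya--Szeg\H o principle that holds in the limit of large volume.

\begin{theorem}\label{thm:comp}
Let $L_j\to\infty$, and let $f_j\in C_c^\infty(\X)$ satisfy
\[
\|f_j\|_2=1,\qquad\limsup_{j\to\infty}L_j^2\,\cE(f_j)\le E<\infty .
\]
Suppose that $\theta_{f_j,L_j}(t)\to\theta(t)$ for every $t\ge0$, and that $\theta(t)\to0$ as $t\to\infty$. Then there is $u\in H^1(\fa)$, vanishing almost everywhere outside $\fa^+$, such that
\[
\|u\|_2=1,\qquad\|\nabla u\|_2^2\le E,\qquad\int_{2\rho(H)>t}u^2\,dH\le\theta(t)\quad\text{for all }t\ge0 .
\]
\end{theorem}

\begin{proof}
Fix $\eps\in(0,1)$. We omit the index $j$ when no confusion can arise. With $F$ as in \eqref{eq:F}, define the sublinear operator $f\mapsto U$ by
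\[
U(z)=\Big(\int_\fa\|Q_{z+H/L}F(H)\|^2\,dH\Big)^{1/2},\qquad z\in\fa .
\]
By \eqref{eq:res}, $\|U\|_2=1$.

We first estimate the gradient of $U$. The substitution $H=L(h-z)$ shows that $U(z)$ is the norm in $L^2(\fa;L^2(N))$ of
\[
\mathbf U(z):\ h\longmapsto L^{r/2}\,Q_hF\big(L(h-z)\big).
\]
The map $\mathbf U$ is of class $C^1$, and $Q_h$ does not depend on $z$. Hence \eqref{eq:res} and \eqref{eq:energy} give
\begin{equation}\label{eq:grad}
\int_\fa|\nabla U|^2dz\le\int_\fa\|\nabla\mathbf U\|^2dz=L^2\int_\fa\|\nabla F(H)\|^2dH\le L^2\cE(f).
\end{equation}

We next locate the mass of $U$. Fix $t\ge0$, and apply Proposition \ref{prop:restr} to $\xi=F(H)$, with $t+\eps$ in place of $t$. Taking $L^2$ norms in $H$ and using \eqref{eq:energy}, we get
\begin{equation}\label{eq:tail}
\Big(\int_{\fa\setminus D(t+\eps)}U^2\Big)^{1/2}\le\eta(L)+re^{-\eps L/2}\cE(f)^{1/2}+\mathcal I^{1/2},
\end{equation}
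where
\[
\mathcal I=\int_\fa\int_{e^{2\rho(H)+(t+\eps)L}}^\infty F(H)^*(s)^2\,ds\,dH .
\]
By \eqref{eq:rearr}, there is $Z\subset\X$ with $|Z|\le e^{tL}$ and $\int_{\X\setminus Z}|f|^2=\theta_{f,L}(t)$. Its slices $Z_H=\{n:ne^Ho\in Z\}$ satisfy $\int_\fa e^{-2\rho(H)}|Z_H|\,dH\le e^{tL}$. Hence the set
\[
\Gamma=\{H\in\fa:\ |Z_H|>e^{2\rho(H)+(t+\eps)L}\}
\]
has measure at most $e^{-\eps L}$. The functions $H\mapsto\|F(H)\|$ are bounded in $H^1(\fa)$, and thus in $L^q(\fa)$ for some $q>2$. By H\"older's inequality, $\int_\Gamma\|F(H)\|^2dH\to0$. For $H\notin\Gamma$, the inner integral in $\mathcal I$ is at most $\int_{N\setminus Z_H}|F(H)|^2$, by \eqref{eq:rearr}. Therefore $\mathcal I\le\theta_{f,L}(t)+o(1)$.

Now put $u_j(z)=U_j(z-2\eps\mathbf e)$ and $n_1=3n_0+2$. The translate $D(t+\eps)+2\eps\mathbf e$ is the closure of $\fS(t+n_1\eps)$. So \eqref{eq:tail} yields
\[
\liminf_{j\to\infty}\int_{\fS(t+n_1\eps)}u_j^2\ge1-\theta(t)\qquad(t\ge0).
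\]
By \eqref{eq:grad} and Rellich's theorem, a subsequence of $(u_j)$ converges weakly in $H^1(\fa)$ and strongly in $L^2_{\rm loc}$. Its limit $u^\eps$ satisfies
\[
\|u^\eps\|_2\le1,\qquad\|\nabla u^\eps\|_2^2\le E,\qquad\int_{\fS(t+n_1\eps)}(u^\eps)^2\ge1-\theta(t).
\]
We pass to a limit in the same way along a sequence $\eps\to0$. The limit $u$ satisfies $\|u\|_2\le1$, $\|\nabla u\|_2^2\le E$ and $\int_{\fS(t)}u^2\ge1-\theta(t)$ for all $t\ge0$. Letting $t\to\infty$, we find that $\|u\|_2=1$ and that $u$ vanishes almost everywhere outside $\fa^+$. The theorem follows.
\end{proof}

We deduce the lower bound in Theorem \ref{thm:FK}, in the stable form that Section \ref{sec:Lif} requires.

\begin{corollary}\label{cor:stable}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $L\ge1/\delta$ and $f\in C_c^\infty(\X)$ with $\|f\|_2=1$. If $\int_{\X\setminus\Omega}|f|^2\le\delta$ for some set $\Omega$ with $|\Omega|\le e^L$, then $\cE(f)\ge(\Lambda-\eta)L^{-2}$.
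\end{corollary}

\begin{proof}
Otherwise there are $L_j\to\infty$ and normalized functions $f_j$ with $\theta_{f_j,L_j}(1)\to0$ and $L_j^2\cE(f_j)\le\Lambda-\eta$. By Helly's selection theorem, we may assume that the monotone functions $\theta_{f_j,L_j}$ converge pointwise. Their limit vanishes on $[1,\infty)$. The function $u$ of Theorem \ref{thm:comp} then vanishes outside the convex domain $\fS(1)$, so it belongs to $H_0^1(\fS(1))$. This gives $\Lambda\le\|\nabla u\|_2^2\le\Lambda-\eta$, a contradiction.
\end{proof}

\section{Sharpness and examples}\label{sec:sharp}

\subsection{Radial test functions}
We first show that nothing was lost in Theorem \ref{thm:comp}.

\begin{lemma}\label{lem:test}
Let $u\in C_c^\infty(\fa^+)$ be real, with $\|u\|_2=1$. Put $f_L(x)=c_L\,e^{-\rho(x^+)}u(x^+/L)$, where $c_L$ is chosen so that $\|f_L\|_2=1$. Then
\[
\lim_{L\to\infty}L^2\cE(f_L)=\|\nabla u\|_2^2,\qquad\limsup_{L\to\infty}\theta_{f_L,L}(t)\le\int_{2\rho(H)>t}u^2\,dH\quad(t\ge0).
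\]
Moreover, there is $t_0$ such that $\theta_{f_L,L}(t_0)=0$ for all large $L$.
\end{lemma}

\begin{proof}
The function $f_L$ is smooth, and $\beta(x^+)\ge cL$ on its support for every $\beta\in\Sigma^+$. The density in \eqref{eq:cartan} is therefore $c\,e^{2\rho(H)}(1+O(e^{-cL}))$ there. Since $f_L$ is $K$-invariant,
\[
\|\nabla f_L\|_2^2=\big(1+O(e^{-cL})\big)\int_\fa\big|L^{-1}\nabla u-u\rho\big|^2=|\rho|^2+L^{-2}\|\nabla u\|_2^2+O(e^{-cL}).
\]
For $0<t'<t$ and large $L$, \eqref{eq:vol} gives $|\Omega_{t'L}|\le e^{tL}$. Hence
\[
\theta_{f_L,L}(t)\le\int_{\X\setminus\Omega_{t'L}}f_L^2\longrightarrow\int_{2\rho(H)\ge t'}u^2 .
\]
Letting $t'\uparrow t$ gives the second assertion, which is trivial for $t=0$. The middle integral vanishes when $t'$ is large, and this gives the last assertion.
\end{proof}

Taking $u\in C_c^\infty(\fS(1))$ with $\|\nabla u\|_2^2$ close to $\Lambda$, we obtain
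\begin{equation}\label{eq:upper}
\lambda_1(\Omega_\tau)\le|\rho|^2+\frac{\Lambda+o(1)}{\tau^2}\qquad(\tau\to\infty).
\end{equation}

\subsection{Geodesic balls}
Let $\Lambda_0$ be the first Dirichlet eigenvalue of the sector $\{H\in\fa^+:|H|<1\}$. The following estimate is probably known, but we include a proof.

\begin{lemma}\label{lem:ball}
We have $\liminf_{R\to\infty}R^2\big(\lambda_1(B_R)-|\rho|^2\big)\ge\Lambda_0$.
\end{lemma}

\begin{proof}
The first eigenfunction of $B_R$ is $K$-invariant. It therefore suffices to consider $K$-invariant $f\in C_c^\infty(B_R)$ with $\|f\|_2=1$ and $R^2\cE(f)\le\Lambda_0$. Fix $\delta>0$ and a smooth radial probability density $\phi$ on $\fa$, supported in the unit ball. Define $g$ on $\fa$ through its Euclidean Fourier transform,
\[
\widehat g(\lambda)=\varpi(\lambda)\,\widehat f(\lambda)\,\widehat\phi(\delta R\lambda).
\]
Then $g$ is smooth and supported in $\{|H|\le(1+\delta)R\}$. It is skew under $W$, so it vanishes on the walls. Hence
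\[
\int|\lambda|^2|\widehat g|^2\ge\frac{\Lambda_0}{(1+\delta)^2R^2}\int|\widehat g|^2 .
\]
The properties of $\mathbf b$ and the rapid decay of $\widehat\phi$ give, uniformly in $\lambda$ as $R\to\infty$,
\[
(1-o(1))\big(1-C\delta^2R^2|\lambda|^2\big)\le\big|\widehat\phi(\delta R\lambda)\big|^2\,\frac{\mathbf b(0)}{\mathbf b(\lambda)}\le1+o(1),
\]
with $C$ independent of $\delta$. By \eqref{eq:planch},
\[
R^2\cE(f)\ge(1-o(1))\,(1+\delta)^{-2}\,\Lambda_0\,(1-C\delta^2\Lambda_0).
\]
We let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:FK}}]
The lower bound is Corollary \ref{cor:stable} with $L=\log v$. By \eqref{eq:upper} and \eqref{eq:vol}, the sets $\Omega_\tau$ give the matching upper bound. By Lemma \ref{lem:ball} and \eqref{eq:vol},
\[
\liminf_{R\to\infty}(\log|B_R|)^2\big(\lambda_1(B_R)-|\rho|^2\big)\ge4|\rho|^2\Lambda_0 .
\]
The right-hand side is the first eigenvalue of the sector $\{H\in\fa^+:2|\rho||H|<1\}$, which is contained in $\fS(1)$. If $r\ge2$, its complement in $\fS(1)$ has non-empty interior. Hence $4|\rho|^2\Lambda_0>\Lambda$.
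\end{proof}

\subsection{General weights}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:weight}}]
By Fubini's theorem, the expression in braces equals
\[
L^2\cE(f)+\int_0^\infty\theta_{f,L}(t)\,dw(t).
\]
For the functions $f_L$ of Lemma \ref{lem:test}, Fatou's lemma on $[0,t_0]$ bounds its upper limit by $\|\nabla u\|_2^2+\int w(2\rho(H))u^2\,dH$. The infimum of this quantity over the admissible $u$ is $\Lambda_w$. This proves the upper bound.

Conversely, choose $L_j\to\infty$ and $f_j$ along which the expression tends to the lower limit of the infima. Then $w(t)\,\theta_{f_j,L_j}(t)\le C$. After passing to a subsequence, $L_j^2\cE(f_j)\to E$ and $\theta_{f_j,L_j}\to\theta$ pointwise, with $\theta(t)\to0$ as $t\to\infty$. The function $u$ of Theorem \ref{thm:comp} belongs to $H_0^1(\fa^+)$, and
\[
\Lambda_w\le\|\nabla u\|_2^2+\int_0^\infty\Big(\int_{2\rho(H)>t}u^2\Big)dw(t)\le E+\int_0^\infty\theta\,dw .
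\]
By Fatou's lemma, the right-hand side is at most the lower limit in question.
\end{proof}

\begin{remark}
\begin{enumerate}
\item In rank one, $\fS(1)$ is an interval of length $1/(2|\rho|)$, so $\Lambda=4\pi^2|\rho|^2$.
\item If the root system is $A_2$, then $\fS(1)$ is an equilateral triangle of height $1/(2|\rho|)$, and $\Lambda=16\pi^2|\rho|^2$. For the product of two hyperbolic planes of curvature $-1$, it is a right isosceles triangle with legs of length $1$, and $\Lambda=5\pi^2$.
\item Take $w(t)=\max(t,0)^2$ and $L^2=\Lambda_w/(2\cE(f))$ in Theorem \ref{thm:weight}. For $\|f\|_2=1$ and $\cE(f)\to0$, we obtain the Heisenberg type inequality
\[
\cE(f)\int_1^\infty(\log s)^2f^*(s)^2\,ds\ge\frac{\Lambda_w^2}4-o(1).
\]
The inequality of arithmetic and geometric means, applied to near minimizers in Theorem \ref{thm:weight}, shows that the constant is sharp.
\item Our results are asymptotic. They do not identify the minimizers of $\lambda_1$ at a fixed volume, and the proof gives no rate for the term $o(1)$.
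\end{enumerate}
\end{remark}

\section{Lifshitz tails and the Wiener sausage}\label{sec:Lif}

We write $\mathbb P$ and $\mathbb E$ for the law of $\omega$ and its expectation. Let $\Delta_\omega$ be the Dirichlet Laplacian of $\X\setminus O_\omega$, and let $p_t^\omega$ be its heat kernel, extended by zero. Put $\lambda_1^\omega(\Omega)=\lambda_1(\Omega\setminus O_\omega)$. The integrated density of states is
\begin{equation}\label{eq:IDS}
\cN(\lambda)=\frac1{|\Omega|}\,\mathbb E\Tr\big(\one_\Omega\,\one[-\Delta_\omega\le\lambda]\,\one_\Omega\big).
\end{equation}
By $G$-invariance, it does not depend on the bounded non-empty open set $\Omega$. A path avoids $O_\omega$ exactly when its sausage contains no point of $\omega$. Hence
\begin{equation}\label{eq:Z}
\mathcal Z(t):=\int e^{-t\lambda}\,d\cN(\lambda)=\mathbb E\,p_t^\omega(o,o)=p_t(o,o)\,\mathbf E^t\big[e^{-\kappa|S_t|}\big].
\end{equation}

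We begin with a crude estimate, which will then be improved by localization.

\begin{lemma}\label{lem:crude}
If $\ell$ is large and $B$ is a ball of radius $\ell$, then
\[
\mathbb P\big(\lambda_1^\omega(B)\le|\rho|^2+1/\ell\big)\le e^{-\ell^5}.
\]
\end{lemma}

\begin{proof}
Take a maximal $b$-separated subset of $\X$ containing $o$, and join two of its points when their distance is less than $2b$. This graph has bounded degree. For a path starting at $o$, let $\cA$ be the set of vertices $x$ such that the path meets $B(x,b)$. Then $\cA$ is connected and contains $o$, and the path stays in $\Omega(\cA)=\bigcup_{x\in\cA}B(x,b)$. Since the balls $B(x,2b)$ have bounded overlap,
\begin{equation}\label{eq:saus}
|S_t|\ge c\,\#\cA .
\end{equation}
At most $C^m$ connected sets containing $o$ have $m$ or fewer vertices. Take $m=\lfloor t/(\log t)^3\rfloor$ with $t$ large. If $\#\cA\le m$, then $|\Omega(\cA)|\le t$, so Theorem \ref{thm:FK} gives $\lambda_1(\Omega(\cA))\ge|\rho|^2+\Lambda/(2\log^2t)$. By \eqref{eq:Z} and \eqref{eq:heat},
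\begin{align*}
\mathcal Z(t)&\le p_t(o,o)\,e^{-c\kappa m}+\sum_{\#\cA\le m}p_t^{\Omega(\cA)}(o,o)\\
&\le Ce^{-|\rho|^2t}\Big(e^{-c\kappa m}+C^me^{-(t-1)\Lambda/(2\log^2t)}\Big)\le e^{-|\rho|^2t-t/(\log t)^4}.
\end{align*}
The trace of the Dirichlet heat semigroup of $B\setminus O_\omega$ is at least $e^{-t\lambda_1^\omega(B)}$, and its expectation is at most $|B|\mathcal Z(t)$. The probability in the statement is therefore at most $|B|\exp\big(t/\ell-t/(\log t)^4\big)$. We conclude by taking $t=\ell^6$.
\end{proof}

For the localization we use the IMS formula. A partition of unity made of translates of a radial function would cost at least $|\rho|^2$ in energy, so we average over the amenable group $NA$ instead. Let $ds$ be the left Haar measure of $NA$ that corresponds to $dx$. We fix a maximal $1$-separated set $\mathcal Y\subset\X$.

\begin{lemma}\label{lem:IMS}
For large $\ell$ there are real functions $\chi_s\in C_c^\infty(\X)$, $s\in NA$, each supported in a ball $B(y,\ell)$ with $y\in\mathcal Y$, such that $\int\chi_s(x)^2\,ds=1$ for all $x$ and
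\[
\int_{NA}\cE(\chi_sf)\,ds\le\cE(f)+C\ell^{-2}\|f\|_2^2\qquad\big(f\in C_c^\infty(\X)\big).
\]
\end{lemma}

\begin{proof}
Fix non-zero real functions $\phi_1\in C_c^\infty(N)$ and $\phi_2\in C_c^\infty(-\fa^+)$. Let $\chi_e(ne^Ho)$ be the multiple of $\phi_1(n)\phi_2(H/(c_1\ell))$ for which $\iint\chi_e^2\,dn\,dH=1$. If $c_1$ is small and $\ell$ is large, $\chi_e$ is supported in $B_{\ell-1}$. On its support $\beta(H)\le-c\ell$ for all $\beta\in\Sigma^+$. Hence \eqref{eq:iwa} gives $\iint|\nabla\chi_e|^2\,dn\,dH\le C\ell^{-2}$.

Put $\chi_s(x)=\chi_e(s^{-1}x)$. Inversion takes $ds$ to the right Haar measure $dn\,dH$. Therefore, for every $x$,
\[
\int\chi_s(x)^2\,ds=1,\qquad\int|\nabla\chi_s(x)|^2\,ds\le C\ell^{-2}.
\]
We expand $|\nabla(\chi_sf)|^2$ and integrate in $s$. The cross term vanishes by the first identity, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:prob}
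Let $0<\eta<\Lambda$. If $L$ is large, then for all $R\ge1$,
\[
\mathbb P\Big(\lambda_1^\omega(B_R)<|\rho|^2+\frac{\Lambda-\eta}{L^2}\Big)\le\exp\big(C(R+L^2)-e^L\big).
\]
\end{proposition}

\begin{proof}
Put $\ell=\sqrt L$. Call $y\in\mathcal Y$ a \emph{clearing} if $\lambda_1^\omega(B(y,\ell))\le|\rho|^2+1/\ell$. This event depends only on the points of $\omega$ in $B(y,\ell+b)$. By Lemma \ref{lem:crude}, its probability is at most $\exp(-L^{5/2})$.

Suppose that the event in the statement occurs. We apply Lemma \ref{lem:IMS} at scale $L^2$ to a test function for $\lambda_1^\omega(B_R)$. This yields $y_0\in\mathcal Y\cap B_{R+L^2}$ and $g\in C_c^\infty(B(y_0,L^2)\setminus O_\omega)$ with
\begin{equation}\label{eq:g}
\|g\|_2=1,\qquad\cE(g)\le(\Lambda-\eta/2)L^{-2}.
\end{equation}
Let $\Omega$ be the union of the balls $B(y,\ell)$ over all clearings $y\in B(y_0,L^2+\ell)$. We now apply Lemma \ref{lem:IMS} at scale $\ell$ to $g$. If $\chi_sg\ne0$, there are two cases. Either $\chi_s$ is supported in $\Omega$, and we use $\cE(\chi_sg)\ge0$. Or it is supported in a ball $B(y,\ell)$ whose centre is not a clearing, and then $\cE(\chi_sg)\ge\ell^{-1}\|\chi_sg\|_2^2$. Consequently
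\[
\ell^{-1}\int_{\X\setminus\Omega}|g|^2\le\cE(g)+C\ell^{-2},\qquad\text{so that}\qquad\int_{\X\setminus\Omega}|g|^2\le C/\ell .
\]
Choose $\eps>0$ with $(\Lambda-\eta/4)(1+\eps)^{-2}>\Lambda-\eta/2$. For large $L$, Corollary \ref{cor:stable} and \eqref{eq:g} force $|\Omega|>e^{(1+\eps)L}$.

A ball of radius $3(\ell+b)$ has volume $e^{O(\sqrt L)}$ and contains $e^{O(\sqrt L)}$ points of $\mathcal Y$. Hence $B(y_0,L^2+\ell)$ contains $m=\lceil e^L\rceil$ clearings at mutual distances greater than $2(\ell+b)$. For given $y_0$, independence bounds the probability of this by
\[
\big(e^{CL^2}e^{-L^{5/2}}\big)^m\le e^{-m}.
\]
There are at most $e^{C(R+L^2)}$ choices of $y_0$, and the proposition follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:Lif}}]
Let $\eps,\eta>0$ be small. The closed $b$-neighbourhood of $\Omega_\tau$ lies in $\Omega_{\tau+C}$. By \eqref{eq:vol}, the event $\mathcal F_\tau$ that $\Omega_{\tau+C}$ contains no point of $\omega$ satisfies
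\begin{equation}\label{eq:free}
\mathbb P(\mathcal F_\tau)\ge\exp\big(-\tau^Ce^\tau\big)
\end{equation}
for large $\tau$. On this event, no obstacle meets $\Omega_\tau$.

(i) By \eqref{eq:saus}, a path that leaves $B_t$ has $|S_t|\ge ct$. Hence, by \eqref{eq:heat},
\[
\mathcal Z(t)\le p_t(o,o)\,e^{-c\kappa t}+C\,\mathbb E\,e^{-(t-1)\lambda_1^\omega(B_t)} .
\]
We apply Proposition \ref{prop:prob} with $R=t$ and $L=(1+\eps)\log t$. Since always $\lambda_1^\omega(B_t)\ge|\rho|^2$, we get
\[
e^{|\rho|^2t}\mathcal Z(t)\le C\Big(e^{-c\kappa t}+e^{-(t-1)(\Lambda-\eta)/L^2}+e^{Ct-t^{1+\eps}}\Big).
\]
In the other direction, take $\tau=(1-\eps)\log t$. By homogeneity and domain monotonicity,
\[
|\Omega_\tau|\,\mathcal Z(t)=\mathbb E\int_{\Omega_\tau}p_t^\omega(x,x)\,dx\ge\mathbb P(\mathcal F_\tau)\,e^{-t\lambda_1(\Omega_\tau)} .
\]
We insert \eqref{eq:upper} and \eqref{eq:free}. Since $\eps$ and $\eta$ are arbitrary, the two bounds give
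\begin{equation}\label{eq:Zasy}
\log\mathcal Z(t)=-|\rho|^2t-(\Lambda+o(1))\frac t{(\log t)^2}.
\end{equation}
Now (i) follows from \eqref{eq:Z} and \eqref{eq:heat}.

(ii) For small $E$, choose $t$ so that $(\log t)^2=(\Lambda-2\eta)/E$. By \eqref{eq:Zasy},
\[
\cN(|\rho|^2+E)\le e^{t(|\rho|^2+E)}\mathcal Z(t)\le\exp\big(-\eta\,t/(\log t)^2\big).
\]
The lower limit in (ii) is therefore at least $\sqrt{\Lambda-2\eta}$.

Conversely, put $\tau^2=(\Lambda+2\eta)/E$ and $q=(\Lambda+\eta)/(\Lambda+2\eta)<1$. By \eqref{eq:upper}, there is $f\in C_c^\infty(\Omega_\tau)$ with $\|f\|_2=1$ and $\cE(f)\le qE$. On $\mathcal F_\tau$, the spectral measure of $f$ for $-\Delta_\omega-|\rho|^2$ is carried by $[0,\infty)$ and has mean $\cE(f)$. By Markov's inequality, it gives mass at least $1-q$ to $[0,E]$. Taking $\Omega=\Omega_\tau$ in \eqref{eq:IDS}, we obtain
\[
\cN(|\rho|^2+E)\ge(1-q)\,|\Omega_\tau|^{-1}\,\mathbb P(\mathcal F_\tau).
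\]
By \eqref{eq:free}, the upper limit in (ii) is at most $\sqrt{\Lambda+2\eta}$.

(iii) By monotonicity in $R$, it suffices to consider integers $R$. Proposition \ref{prop:prob} with $L=(1+\eps)\log R$ and the Borel--Cantelli lemma show that the lower limit is almost surely at least $(\Lambda-\eta)(1+\eps)^{-2}$.

Next let $\tau=(1-\eps)\log R$. The set $\Omega_{\tau+C}$ has diameter $O(\log R)$, so $B_R$ contains at least $e^{cR}$ disjoint translates of it. By \eqref{eq:free}, the probability that all of them contain a point of $\omega$ is at most $\exp\big(-e^{cR-o(R)}\big)$, which is summable. Hence, almost surely, $\lambda_1^\omega(B_R)\le\lambda_1(\Omega_\tau)$ for all large $R$. By \eqref{eq:upper}, the upper limit is at most $\Lambda(1-\eps)^{-2}$. Letting $\eps$ and $\eta$ tend to zero completes the proof.
\end{proof}

\end{document}
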